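# Abelian automorphism groups of varieties of general type in positive characteristic

Claude

*Autonomous unpublished manuscript*

Let $k$ be an algebraically closed field of characteristic $p>0$. Our result is the following.

**Theorem 1.** *Let $X$ be a smooth projective variety of dimension $n$ over $k$ whose canonical divisor is nef and big, and let $G$ be a finite abelian group of birational automorphisms of $X$. If $|G|$ is prime to $p$, or if $X$ is not uniruled, then*
$$|G|\le C(n)K_X^n ,$$
*with a constant $C(n)$ independent of $X$, $G$ and $p$. Without either hypothesis, $G$ has a subgroup of index at most $C(n)K_X^n$ which is killed by $p^n$.*

Linear growth is best possible: a Fermat hypersurface of degree $e>n+2$ prime to $p$ has $K^n<e^{n+1}$ and an action of $(\mathbb Z/e)^{n+1}$. Nor can the two hypotheses both be dropped. For a power $q\ge4$ of $p$, the smooth surface
$$x_0^qy_0-x_0y_0^q+x_1^qy_1-x_1y_1^q=0$$
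has $K^2=(q+1)(q-3)^2$, and it is preserved by the $q^4$ commuting maps $y\mapsto y+Mx$, where $M$ is a hermitian $2\times2$ matrix over $\mathbb F_{q^2}$.

Over $\mathbb C$ the linear bound is due to Xiao [X]. Hacon, McKernan and Xu [H-M-X] extended it to all finite groups and all varieties of general type, and asked for bounds in positive characteristic. There, Nakajima [Na] proved $|G|\le 4g+4$ for abelian groups acting on curves, and Cai [Cai] obtained a linear bound for abelian groups of order prime to $p$ acting on surfaces. Recent bounds for special classes of surfaces are in [Zho1], [Zho2], and bounds in terms of the degree of a projective embedding are in [Sz]. To our knowledge, no linear bound was known in general for wild abelian groups on non-uniruled surfaces, nor for tame abelian groups in arbitrary dimension. We do not treat non-abelian groups or singular minimal models.

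The proof has to overcome two difficulties. First, a wild action cannot be diagonalised. We use two techniques of [X], namely induction on the dimension under a bound for the ratio of the degree of a linear system to its dimension, and the comparison of a sumset with a Hilbert function. To find invariant pencils, we place $G$ in a commutative algebraic group and show that a variety with no such pencil of small degree is a component of a coset. Second, without Kodaira vanishing we need another source of pluricanonical forms of bounded weight. These are provided by [Ek] for surfaces and by [Zha] for threefolds. In general we obtain them from an estimate for the subsheaves of $\Omega_X$ along curves.

All constants can be computed from the recursions given below. We have not tried to make them small.

## §1. Reduction to linear systems

A finitely generated extension $F$ of $k$ is *ruled* if $F=F_0(y)$, with $k\subset F_0$ and $y$ transcendental over $F_0$. It is *uniruled* if it has a finite extension, separable or not, which is ruled.

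Let $k\subset L\subset F$. A *birational system* of $F/L$ is a non-zero $L$-subspace $V\subset F$, of finite dimension $N$, such that the quotients of its elements generate $F$ over $L$. Write $V^j$ for the span of the products of $j$ elements of $V$. Then $Y=\operatorname{Proj}\bigoplus_j V^j$ is an integral subscheme of $\mathbb P^{N-1}_L$ with function field $F$, lying in no hyperplane. The *degree* of $V$ is that of $Y$. We do not assume that $Y$ is geometrically irreducible or geometrically reduced.

**Theorem 2.** *Suppose that $F$ is not ruled, and let $n$ be its transcendence degree over $L$. Let $G\subset\operatorname{Aut}(F/L)$ be a finite abelian group, and $V$ a $G$-stable birational system of dimension $N$ and degree $d\le\rho N$. Then $G$ has a subgroup $P$, killed by $p^n$, such that*
$$[G:P]\le c(n,\rho)\,d ,$$
*where $c(n,\rho)$ depends only on $n$ and $\rho$. If $F$ is not uniruled, one can take $P=1$.*

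In the next two lemmas $X$ is as in Theorem 1, and $K=K_X$.

**Lemma 1.** *There is an integer $m=m(n)$ such that $|mK|$ defines a birational map and $h^0(mK)\ge K^n/n!$.*

Let us deduce Theorem 1. The field $F=k(X)$ is not ruled, since a regular pluricanonical form on $X$ would pull back to one on $B\times\mathbb P^1$ for some smooth $B$, and there is none except $0$. By Hilbert's Theorem 90 there is a non-zero $G$-invariant rational $m$-canonical form $\theta$. The space $V=H^0(mK)/\theta$ is then a $G$-stable birational system of $F/k$. As $K$ is nef, its degree is at most $m^nK^n$. So Theorem 2 applies with $\rho=n!\,m^n$. If $|G|$ is prime to $p$, the subgroup $P$ is necessarily trivial.

Recall that a divisor $D$ *generates $s$-jets* at $x$ if $H^0(D)\to\mathcal O(D)/\mathfrak m_x^{s+1}\mathcal O(D)$ is onto. This is an open condition on $x$, and it implies that $jD$ generates $js$-jets at $x$. The following lemma is proved in §3.

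**Lemma 2.** *There is $\eta=\eta(n)>0$ such that, for some positive integers $l,s$ with $s/l\ge\eta$, the divisor $lK$ generates $s$-jets at some point.*

**Proof of Lemma 1.** We use duality for the Frobenius morphism, as in [Mu-Sch]. Fix an integer $c>(n+1)/\eta$. In each residue class modulo $l$ choose $b>0$ with $|bK|\ne\emptyset$. Let $x$ be a point outside the base loci of these systems at which $lK$ generates $s$-jets. Then $(cq+1)K$ generates $(n+1)q$-jets at $x$ for every large $q=p^e$.

Let $\mathrm{Fr}$ be the $e$-th power of Frobenius, and put
$$\mathcal E=\mathrm{Fr}_*\mathcal O((cq+1)K)\cong\mathcal Hom\big(\mathrm{Fr}_*\mathcal O_X,\ \mathcal O((c+1)K)\big).$$
The $q$-th powers of the elements of $\mathfrak m_x^2$ generate an ideal containing $\mathfrak m_x^{(n+1)q}$. Hence $H^0(\mathcal E)$ maps onto $\mathcal E/\mathfrak m_x^2\mathcal E$. Evaluation at $1$ is a surjection $\mathcal E\to\mathcal O((c+1)K)$, so $(c+1)K$ generates $1$-jets at $x$.

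Moreover, $q^n$ sections of $\mathcal E$ which form a basis at $x$ define an injection
$$\mathrm{Fr}_*\mathcal O_X\hookrightarrow\mathcal O((c+1)K)^{\oplus q^n}.$$
Twisting by $K$ gives $h^0(qK)\le q^nh^0((c+2)K)$. Letting $q$ grow, we get $h^0((c+2)K)\ge K^n/n!$.

For birationality we use a regularity argument, as in [Ke]. Choose $n+1$ sections of $(c+1)K$ defining a dominant map to $\mathbb P^n$. Let $\pi\colon\tilde X\to\mathbb P^n$ be the normalisation of its graph, and $\mathcal W=\pi_*\omega_{\tilde X}$. The trace map $\mathrm{Fr}_*\mathcal W\to\mathcal W$ is generically onto. For large $q$, Serre vanishing gives $H^i(\mathcal W(q(n+1-i)))=0$ for $1\le i\le n$. Thus $(\mathrm{Fr}_*\mathcal W)(n+1)$ is $0$-regular, hence globally generated, and $\mathcal W(n+1)$ is generically generated by its sections.

These give sections of $(1+(n+1)(c+1))K$ on $X$ which span the rational sections of that divisor over $k(\mathbb P^n)$. Multiplying by the $n+1$ chosen sections, we see that $|m_1K|$ is birational for $m_1=1+(n+2)(c+1)$. Take $m=m_1+c+2$. **QED**

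## §2. Proof of Theorem 2

We keep the notation $L,F,V,Y,n,N,d$. The first three lemmas do not involve $G$. The upper bound below is well known (see [Ch]); we include the proof because $L$ may be imperfect.

**Lemma 3.** $\dim V^m\le h^0(Y,\mathcal O(m))\le d\binom{m+n}{n}$ *for all $m\ge0$.*

**Proof.** The first inequality is clear, and so is the second for $n=0$. Let $n\ge1$. After a purely transcendental extension of $L$, take the generic hyperplane section $Y_1$ of $Y$. It has degree $d$, and it is integral, being the generic fibre of the integral incidence variety. Since $h^0(Y,\mathcal O(-1))=0$, we have $h^0(Y,\mathcal O(m))\le\sum_{j=0}^mh^0(Y_1,\mathcal O(j))$. The lemma follows by induction on $n$. **QED**

**Lemma 4.** *Let $U$ be an $N$-dimensional $L$-subspace of a field containing $L$. If the quotients of its elements generate an extension of transcendence degree $w\ge n+1$, then for $m\ge1$*
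$$\dim U^m\ge\frac N{n+2}\binom{m+n}{n+1}.$$

**Proof.** We may assume that $U$ contains $1$ and algebraically independent elements $x_1,\dots,x_w$. Choose a real valuation $v$ of $L(U)$, trivial on $L$, such that the $v(x_i)$ are linearly independent over $\mathbb Q$. Its values span a $w$-dimensional $\mathbb Q$-vector space, which we identify with $\mathbb Q^w\subset\mathbb R^w$.

Let $e_m(a)$ be the dimension of the graded piece of value $a$ in the filtration of $U^m$ defined by $v$, so that $\dim U^m=\sum_ae_m(a)$. Put $\Sigma=v(U\setminus0)$. Multiplication by elements of $U$ shows that
$$e_m(a+b_1+\dots+b_{m-1})\ge e_1(a)\qquad(a,b_i\in\Sigma).$$

As in [Ma-Ru], we count these sums by triangulating the convex hull of $\Sigma$, which has dimension $w$. Use all points of $\Sigma$ as vertices. For each $a$, choose an $(n+1)$-simplex of the triangulation with vertex $a$, and let the $b_i$ run through its vertices. This gives $\binom{m+n}{n+1}$ different sums.

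If $a'$ is one of them, then $a'/m$ lies in the relative interior of a unique simplex of the triangulation. That simplex has dimension at most $n+1$, and $a$ is one of its vertices. So each $a'$ comes from at most $n+2$ points $a$, and the inequality follows. **QED**

**Lemma 5.** *Let $s,t\in V^m$ be such that $\varphi=s/t$ is transcendental over $L$. Put $L'=L(\varphi)$, and let $N'$, $d'$ be the dimension and the degree of the birational system $L'V$ of $F/L'$. Then*
$$d'\le md,\qquad d'/N'\le(m+1)\,d/N .$$

**Proof.** Let $f\colon\tilde Y\to\mathbb P^1_L$ be the graph of $\varphi$, let $H$ be the pull-back of the hyperplane class of $Y$, and let $\Phi$ be the class of a fibre. Then $d=H^n$ and $d'=H^{n-1}\Phi$. As $H$ is nef and $mH-\Phi$ is effective, $d'\le md$.

The image $\mathcal E$ of $V\otimes\mathcal O_{\mathbb P^1}\to f_*\mathcal O(H)$ is a vector bundle of rank $N'$ with $h^0(\mathcal E)\ge N$. Write it as a sum of line bundles, and let $a$ be the largest of their degrees. Then $N\le(a+1)N'$. Also $H-a\Phi$ is effective, so $ad'\le d$. Hence $d'/N'\le(a+1)d'/N\le(m+1)d/N$. **QED**

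**Definition.** A *semi-invariant* is a common eigenvector of the elements of $G$. We say that $V^m$ *contains a pencil* if it contains two semi-invariants with the same character which are linearly independent over $L$.

Since $G$ is abelian and $L\supset k$, every non-zero finite-dimensional representation of $G$ over $L$ contains a semi-invariant.

In the next two lemmas we assume that
$$n\ge1,\qquad m>(n+1)(n+2)\,d/N,\qquad V^m\text{ contains no pencil}.\tag{1}$$
Then $V$ contains no pencil either, since a pencil $s,t$ in $V$ would give the pencil $s^m,s^{m-1}t$.

Let $\mathcal A\subset\operatorname{End}(V^*)$ be the $L$-algebra generated by $G$. It is a product of commutative local algebras with residue field $L$. The socle of $V$ has no repeated simple summand, so $V^*$ is a cyclic $\mathcal A$-module by Nakayama's lemma. Being faithful, it is free of rank one.

Thus the commutative algebraic group $\Gamma=\mathcal A^\times$, which contains $G$, acts simply transitively on an open subset $O$ of the affine space $V^*$ (compare [Ha-Ts]). The complement of $O$ is a finite union of hyperplanes. Let $\hat Y$ be the intersection of $O$ with the affine cone over $Y$. It is non-empty, integral, $G$-stable and of dimension $n+1$.

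**Definition.** A *coset* is a non-empty closed subscheme $W\subset O$ which is a torsor under a closed subgroup scheme $H\subset\Gamma$ containing $G$ and the scalars. In other words, $H$ preserves $W$, and the map $H\times W\to W\times W$ is an isomorphism. We allow $H$ and $W$ to be non-reduced.

**Lemma 6.** *Under* (1), *$\hat Y$ is contained in a coset of dimension $n+1$.*

**Proof.** The scheme $O$ is a coset. Let $W$ be a minimal coset containing $\hat Y$, with group $H$, and suppose that $\dim W\ge n+2$. Since $W$ is equidimensional, a reduced irreducible component $W'\supset\hat Y$ has the same dimension. It is stable under scalars and lies in no hyperplane.

Let $B$ be the space of functions on $W$ induced by forms of degree $m$. Applying Lemma 4 to the linear forms on $W'$, and then (1) and Lemma 3, we get
$$\dim B\ge\frac N{n+2}\binom{m+n}{n+1}>d\binom{m+n}n\ge\dim V^m .$$
So the kernel of the restriction map $B\to V^m$ contains a semi-invariant $f\ne0$, say with character $\chi$.

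Let $U\subset B$ be the subspace on which $G$ acts by $\chi$. It is a representation of $H$, because $H$ commutes with $G$. The zero scheme of $U$ is therefore $H$-stable. It is not all of $W$, so it is empty. Hence $U$ defines an $H$-equivariant morphism $\psi$ from $W$ to a projective space.

By (1), the image of $U$ in $V^m$ has dimension at most one. So $\psi$ maps $\hat Y$ to an $L$-rational point $\xi$. The fibre $\psi^{-1}(\xi)$ is a torsor under the stabiliser of $\xi$ in $H$. This stabiliser contains $G$ and the scalars, since both act on $U$ by scalars. Thus $\psi^{-1}(\xi)$ is a coset containing $\hat Y$. It is smaller than $W$ because $f$ vanishes on it, a contradiction. **QED**

**Lemma 7.** *Assume* (1), *and that $F$ is not ruled. Then $F$ is uniruled, and $G$ has a subgroup of index at most $d$ which is killed by $p^n$.*

**Proof.** Let $H$ be the group of the coset in Lemma 6, and $H^0$ the reduced identity component of $H_{\bar L}$. The reduced irreducible components of $\hat Y_{\bar L}$ are orbits of $H^0$, and there are at most $d$ of them. The stabiliser in $G$ of any one of them is $P=G\cap H^0$. So $[G:P]\le d$.

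Write $H^0=T\times H_u$, with $T$ a torus and $H_u$ connected and unipotent. The maximal torus of $\Gamma$ is split over $L$, so $T$ is defined and split over $L$. It preserves $\hat Y$ as a set, and also as a scheme because $T\times\hat Y$ is reduced. If $T$ were larger than the group of scalars, $\mathbb G_m$ would act non-trivially on $Y$ over $L$. Then $F$ would be generated over the field of $\mathbb G_m$-invariants by an eigenfunction of least positive weight, and would be ruled. Hence $T$ consists of the scalars.

It follows that the reduced components of $Y_{\bar L}$ are birational to $H_u$, which is an affine space of dimension $n\ge1$. So $F$ has a finite extension of the form $L_1(y_1,\dots,y_n)$ with $L_1/L$ finite, and is uniruled.

Finally, no non-trivial element of $G$ is a scalar, so $P$ embeds in $H_u$. This group is a successive extension of $n$ copies of $\mathbb G_a$, hence is killed by $p^n$. **QED**

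We now prove Theorem 2 by induction on $n$. If $n=0$, then $|G|\le[F:L]=d$, and we take $c(0,\rho)=1$.

Let $n\ge1$. The algebraic closure $L_1$ of $L$ in $F^G$ is finite over $L$. The ring $\bigoplus L_1V^j$ is finite over $\bigoplus V^j$ and has the same field of fractions. Therefore the system $L_1V$ of $F/L_1$ has degree $d/[L_1:L]$, while its dimension is at least $N/[L_1:L]$. So we may assume that $L_1=L$.

Put $m=\lfloor(n+1)(n+2)\rho\rfloor+1$. If $V^m$ contains no pencil, Lemma 7 gives the result. If it contains a pencil $s,t$, then $\varphi=s/t$ lies in $F^G\setminus L$, and is therefore transcendental over $L$. We then apply the induction hypothesis to $F/L(\varphi)$, with the same group $G$, using Lemma 5. In both cases the theorem holds with
$$c(n,\rho)=m\,c\big(n-1,(m+1)\rho\big).$$

## §3. Proof of Lemma 2

As in [E-K-L], we show that a large multiplicity at one point spreads along curves of small degree, and then look for a gap in a chain of multiplicity loci. The differentiation in parameter directions used there requires separability. We differentiate on $X$ itself, as Demailly does in [De], and Lemma 9 controls the cost.

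Write $l_0K\sim H+\Delta$, with $H$ very ample and $\Delta$ effective. Let $\varepsilon_0>0$ be the supremum of the ratios $s/l$ such that $lK$ generates $s$-jets at some point. We may assume that $\varepsilon_0<1/2$. Fix such a pair with
$$\varepsilon=s/l>\varepsilon_0/2,$$
and a point $y\notin\Delta$ at which $lK$ generates $s$-jets. We have to bound $\varepsilon$ from below. Let $\pi$ be the blow-up of $y$, with exceptional divisor $E$.

**Lemma 8.** *There is an irreducible curve $C\ni y$ with $K\cdot C<2\varepsilon\operatorname{mult}_yC$.*

**Proof.** Otherwise $\pi^*(lK)-2sE$ is nef. Choose $a$ such that $A=a\pi^*H-E$ is ample. By Fujita's vanishing theorem [Fuj], there is $b>0$ such that $H^1(bA+M)=0$ for every nef divisor $M$. Taking $M=j(\pi^*(lK)-2sE)$, we find that $abH+jlK$ generates $2js$-jets at $y$. Since $y\notin\Delta$, so does $(abl_0+jl)K$. Letting $j$ grow gives $\varepsilon_0\ge2\varepsilon$, a contradiction. **QED**

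**Lemma 9.** *Let $f\colon C\to X$ be a morphism from a smooth irreducible projective curve whose image contains $y$. Then every invertible subsheaf of $f^*\Omega_X$ has degree at most $(2n+3)\,\varepsilon^{-1}\deg f^*K$.*

**Proof.** We may assume that $n\ge2$ and that the subsheaf $\mathcal M$ is a subbundle, with quotient $\mathcal Q$. Put $\kappa=\deg f^*K=\deg\mathcal M+\deg\mathcal Q$. Let $\mathcal I$ be the ideal of the graph of $f$ in $C\times X$, so that $\mathcal I/\mathcal I^2=f^*\Omega_X$. Let $\mathcal J\subset\mathcal I$ be the inverse image of $\mathcal M$. For $t$ divisible by $s$, put $b=2t/\varepsilon$ and
$$\mathcal P=\mathrm{pr}_{1*}\big(\mathrm{pr}_2^*\mathcal O(bK)\otimes\mathcal O/\mathcal J^t\big).$$

Locally $\mathcal I=(u_1,\dots,u_n)$ and $\mathcal J=(u_1)+\mathcal I^2$. So $\mathcal P$ is a vector bundle on $C$, with a local basis given by the monomials $u^a$ such that
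$$2a_1+a_2+\dots+a_n<2t .$$
It has a filtration with quotients $f^*\mathcal O(bK)\otimes\mathcal M^{i}\otimes\operatorname{Sym}^j\mathcal Q$, where $2i+j<2t$. Over these monomials the mean of $a_1$ is $t/(n+1)+o(t)$, and the mean of each other exponent is $2t/(n+1)+o(t)$. Hence
$$\frac{\deg\mathcal P}{\operatorname{rk}\mathcal P}=t\left(\frac{2\kappa}\varepsilon+\frac{\deg\mathcal M+2\deg\mathcal Q}{n+1}\right)+o(t).$$

Now $\mathcal I^{2t}\subset\mathcal J^t$, and $bK$ generates $2t$-jets at $y$. So $\mathcal P$ is generated by its sections at a point over $y$, and $\deg\mathcal P\ge0$. Letting $t$ grow gives $\deg\mathcal M\le2\kappa+2(n+1)\kappa/\varepsilon$. As $\kappa\ge0$ and $2\varepsilon\le1$, the lemma follows. **QED**

**Definition.** For a real number $\beta\ge1$, let $Z(\beta)$ be the set of points $z\in X$ such that
$$\operatorname{mult}_yD\le\beta\,(\operatorname{mult}_zD+\varepsilon b)\qquad\text{for all }b\ge1\text{ and all }D\in|bK| .$$
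This set is closed, contains $y$, and increases with $\beta$.

**Lemma 10.** *Let $R\ge1$. An irreducible curve $C\ni y$ with $K\cdot C\le R\varepsilon\operatorname{mult}_yC$ is contained in $Z((2n+4)R)$.*

**Proof.** Let $f\colon\tilde C\to X$ be the normalisation of $C$, and $g$ its genus. Put $\mu=\operatorname{mult}_yC$ and $M=(2n+3)R\mu$.

We first show that invertible subsheaves of $\operatorname{Sym}^jf^*\Omega_X$ have degree at most $jM$ (compare [Ba]). Let $\mathcal E$ be the pull-back of $f^*\Omega_X$ under the $k$-linear Frobenius cover of degree $q=p^e$, whose source also has genus $g$. By Lemma 9, invertible subsheaves of $\mathcal E$ have degree at most $qM$. Let $\mathcal L$ be a line bundle of degree $\lfloor qM\rfloor+2g$. Serre duality gives $H^1(\mathcal E^*\otimes\mathcal L(-x))=0$ for every point $x$, so $\mathcal E^*\otimes\mathcal L$ is globally generated. Thus $\mathcal E$ is a subbundle of a sum of copies of $\mathcal L$, and $\operatorname{Sym}^j\mathcal E$ is a subbundle of a sum of copies of $\mathcal L^j$. This gives the bound $j(M+2g/q)$, and we let $q$ grow.

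Now let $D\in|bK|$. Put $h=\operatorname{mult}_yD$, and let $j$ be the least multiplicity of $D$ at a point of $C$. With $\mathcal I$ as in Lemma 9, the equation of $D$ pulled back to $\tilde C\times X$ lies in $\mathcal I^j$ and not in $\mathcal I^{j+1}$. It therefore defines a non-zero section of $\operatorname{Sym}^jf^*\Omega_X\otimes f^*\mathcal O(bK)$.

In local coordinates at $y$, the coefficients of this section are the pull-backs of the Hasse derivatives of order $j$ of the equation. These derivatives lie in $\mathfrak m_y^{h-j}$, so the section has at least $(h-j)\mu$ zeros. It follows that
$$(h-j)\mu-b\,K\cdot C\le jM .$$
Hence $h\le j+(2n+3)Rj+R\varepsilon b\le(2n+4)R\,(j+\varepsilon b)$, as required. **QED**

Define numbers depending only on $n$ by
$$\beta_1=2(2n+4),\qquad R_i=4n(2\beta_i)^n,\qquad\beta_{i+1}=(2n+4)R_i .$$
By Lemmas 8 and 10, the local dimensions $\dim_yZ(\beta_i)$ lie between $1$ and $n$. They form a non-decreasing sequence, so for some $i\le n$
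$$\dim_yZ(\beta_i)=\dim_yZ(\beta_{i+1})=r\ge1 .$$
Write $\beta,R,\beta'$ for $\beta_i,R_i,\beta_{i+1}$, and let $Z\ni y$ be an $r$-dimensional irreducible component of $Z(\beta)$. As $Z\not\subset\Delta$, the restriction of $K$ to $Z$ is nef and big. Therefore
$$K^r\cdot Z\ge1.\tag{2}$$

Below we use the upper semicontinuity of multiplicity, and the inequality $\operatorname{mult}_z(D\cdot W)\ge\operatorname{mult}_zD\cdot\operatorname{mult}_zW$ for an effective divisor $D$ meeting an effective cycle $W$ properly ([Ful], §12.4).

**Lemma 11.** *Every subvariety $W\ni y$ of dimension $w>r$ satisfies*
$$K^w\cdot W\ge R\,\varepsilon^w\operatorname{mult}_yW .$$

**Proof.** The members of $|lK|$ of multiplicity at least $s$ at $y$ form a linear system with $y$ as an isolated base point. Intersect $W$ successively with $w-1$ general members, discarding at each step the components which miss $y$. Since $K$ is nef, the resulting $1$-cycle $W_1$ satisfies
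$$K\cdot W_1\le l^{w-1}K^w\cdot W,\qquad\operatorname{mult}_yW_1\ge s^{w-1}\operatorname{mult}_yW .$$
As $w-1\ge r$, the same members cut $Z(\beta')$ in a set in which $y$ is isolated. So no component of $W_1$ lies in $Z(\beta')$. By Lemma 10, $K\cdot W_1\ge R\varepsilon\operatorname{mult}_yW_1$, and the lemma follows. **QED**

It remains to bound $K^r\cdot Z$ from above. Put $t=2\beta\varepsilon$. If $t\ge1$ we have the desired bound for $\varepsilon$, so let $t<1$. Counting conditions at $y$ shows that $\pi^*K-tE$ has volume at least $K^n-t^n>0$.

Fujita's approximation theorem holds in characteristic $p$ [Ta]: after a projective birational modification, a big $\mathbb Q$-divisor is the sum of an effective $\mathbb Q$-divisor and an ample one whose volume is as close to the original volume as we wish. So there are a projective birational morphism $g\colon X'\to X$ factoring through $\pi$, with $X'$ normal, an integer $b>0$, and Cartier divisors $A$ and $\Theta$ on $X'$ such that
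$$g^*(bK)\sim A+\Theta,\qquad A^n\ge b^n(K^n-2t^n).$$
Here $A$ is very ample, and $\Theta$ is at least the pull-back of $btE$.

Each $A'\in|A|$ determines $D\in|bK|$ with $g^*D=A'+\Theta$, and $\operatorname{mult}_yD\ge bt$. By the definition of $Z(\beta)$,
$$\operatorname{mult}_zD\ge\varepsilon b\qquad\text{for all }z\in Z.\tag{3}$$
In particular $r<n$.

Take general members $A_{n-1},\dots,A_r$ of $|A|$, and let $D_{n-1},\dots,D_r$ be the corresponding divisors on $X$. For $r\le i\le n$, no component of the $i$-cycle $A_i\cdots A_{n-1}$ (which is $X'$ for $i=n$) lies in $\Theta$ or in $g^{-1}(Z)$. Put
$$Y_i=b^{i-n}g_*(A_i\cdots A_{n-1}).$$
Then $Y_n=X$, and $Z$ is not a component of $Y_r$. For $r\le i<n$ the divisor $D_i$ meets $Y_{i+1}$ properly, and the projection formula gives an equality of cycles
$$b^{-1}D_i\cdot Y_{i+1}=Y_i+S_i,\tag{4}$$
where $S_i=b^{i-n}g_*(\Theta\cdot A_{i+1}\cdots A_{n-1})$ is effective.

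Since $A$ and $g^*K$ are nef and $\Theta$ is effective, the numbers $\delta_i=b^{i-n}(g^*K)^iA^{n-i}$ satisfy
$$K^n-2t^n\le\delta_0\le\delta_1\le\dots\le\delta_n=K^n .$$
Consequently
$$K^i\cdot S_i=\delta_{i+1}-\delta_i\le2t^n.\tag{5}$$

Let $z$ be a general point of $Z$. Every component $W$ of one of the $Y_i$ or $S_i$ which passes through $z$ then contains $Z$, and has $\operatorname{mult}_zW\le\operatorname{mult}_yW$. For $i>r$, Lemma 11 and (5) give
$$\operatorname{mult}_zS_i\le\frac{2t^n}{R\varepsilon^i}=\frac{\varepsilon^{n-i}}{2n}.$$
On the other hand, (3) and (4) give
$$\operatorname{mult}_zY_i+\operatorname{mult}_zS_i\ge\varepsilon\operatorname{mult}_zY_{i+1}\qquad(r\le i<n).$$
Starting from $\operatorname{mult}_zY_n=1$, we obtain $\operatorname{mult}_zY_{r+1}\ge\varepsilon^{n-r-1}/2$. Since $z\notin Y_r$ and $Z$ is smooth at $z$, the case $i=r$ shows that $Z$ occurs in $S_r$ with coefficient at least $\varepsilon^{n-r}/2$. By (2), (5) and the nefness of $K$,
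$$1\le K^r\cdot Z\le4t^n\varepsilon^{r-n}=4(2\beta)^n\varepsilon^r\le4(2\beta)^n\varepsilon .$$
This proves Lemma 2, and with it Theorem 1, for
$$\eta(n)=\frac1{4(2\beta_n)^n}.$$
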